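\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm, enumerate}
\usepackage[left=1.3in,right=1.3in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Sc}{\mathrm{Sc}}
\newcommand{\ind}{\mathrm{Ind}}
\newcommand{\spf}{\mathrm{sf}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathcal N}
\newcommand{\B}{\mathcal B}
\numberwithin{equation}{section}

\begin{document}
\title[Nonnegative scalar curvature at infinity]{A Cohn-Vossen--Huber finiteness theorem for nonnegative scalar curvature at infinity}
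\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A complete surface whose curvature is nonnegative outside a compact set has finite genus. We extend this theorem to scalar curvature on spin manifolds of dimension $n\not\equiv 1 \pmod 4$. The role of a handle is played by a compact region with nontrivial higher index, such as a torus summand. No uniform positivity, decay rate or bounded geometry is assumed. The theorem follows from a Gauss--Bonnet inequality, sharp for surfaces, which bounds the number of such regions in a manifold with boundary by the number of small Dirac eigenvalues of the boundary. As an application, we show that a $\varprojlim^1$ index is the only obstruction to nonnegative scalar curvature at infinity on a class of infinite connected sums.
\end{abstract}

\maketitle

\section{Introduction}

By classical work of Cohn-Vossen \cite{CV} and Huber \cite{Huber}, a complete surface whose curvature is nonnegative outside a compact set has finite genus. In higher dimensions, index theory provides several obstructions to positive scalar curvature that live at infinity. Among them are the index of Chang, Weinberger and Yu \cite{CWY}, the $\varprojlim^1$ index with which Weinberger, Xie and Yu answered Gromov's compactness question \cite{WXY}, and the obstruction from $K$-area escaping to infinity, conjectured by Gromov \cite[Section 4.7]{Gromov} and proved by Chow \cite{Chow}. All three require the scalar curvature to be \emph{uniformly} positive. The relative index method of Gromov and Lawson \cite{GL83, Zhang} needs no uniformity, but it needs nonnegative scalar curvature \emph{everywhere}.

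Much less is known under the hypothesis of the classical theorem. The manifold $\R^2\times T^{n-2}$ has a complete metric of positive scalar curvature, so the higher index of a cross-section is not an obstruction. Lott has raised the question, for handlebodies, whether index theory can detect an end obstruction to nonnegative scalar curvature \cite[Section 4]{Lott}. There are topological results in dimension three \cite{Lott, YZ}, and lower bounds for volume growth in higher dimensions \cite{BZ, Liu}. The most direct analogue of the finite genus theorem is the following.

\begin{question}\label{q}
Let $M$ be a complete manifold whose scalar curvature is nonnegative outside a compact set. Can $M$ have infinitely many tori, or other aspherical manifolds, as connected summands?
\end{question}

By a \emph{region} we mean a compact codimension zero submanifold $V$ with nonempty boundary, contained in the interior of the ambient manifold. A map $V/\partial V\to B\Gamma$ gives a spin region a higher index, and we call $V$ \emph{essential} if some such index is nontrivial in the sense of Definition \ref{def:ess}. For example, the complement of a ball in a closed aspherical spin manifold is essential whenever the fundamental group satisfies the Baum--Connes conjecture. The first main result is a finiteness theorem for these regions.

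\begin{theorem}[cf. Theorem \ref{thm:finite}]\label{thm:finite-intro}
Let $M$ be a connected complete spin manifold of dimension $n\not\equiv 1\pmod 4$ whose scalar curvature is nonnegative outside a compact set. Then the complement of some compact subset of $M$ contains no essential region. If $n$ is even, the same holds for regions of infinite $K$-area.
\end{theorem}

In these dimensions, therefore, an infinite connected sum of tori or of closed hyperbolic spin manifolds has no complete metric with nonnegative scalar curvature outside a compact set. It is enough to assume that the operator $-4\Delta+\Sc$ is nonnegative outside a compact set. This gives a higher dimensional version of Fischer-Colbrie's theorem \cite{FC} that minimal surfaces of finite index have finite genus (Corollary \ref{cor:minimal}).

Theorem \ref{thm:finite-intro} follows from a quantitative statement, which is our second main result. For a closed Riemannian spin manifold $\Sigma$ and $h_0\geq 0$, let $\N(\Sigma,h_0)$ be the number of eigenvalues of the Dirac operator of $\Sigma$ in $[-h_0/2,h_0/2]$, counted with multiplicity. Mean curvature is taken with respect to the outer normal, so that it equals $n-1$ on the boundary of the unit ball.

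\begin{theorem}[Gauss--Bonnet inequality]\label{thm:GB}
Let $U$ be a connected complete spin manifold of dimension $n\not\equiv 1\pmod 4$, compact or not, with nonempty compact boundary $\Sigma$. Suppose $\Sc\geq 0$ on $U$ and $H\geq -h_0$ on $\Sigma$. If $U$ contains $N$ disjoint essential regions, then
\[ 2N\leq \N(\Sigma,h_0). \]
\end{theorem}

Equality holds for flat surfaces of every positive genus (Remark \ref{rmk:sharp}). By Weyl's law the right-hand side is asymptotic to a dimensional constant times $h_0^{n-1}\mathrm{vol}(\Sigma)$ as $h_0\to\infty$.

Let us describe the idea of the proof. A concave boundary contributes a negative term to the Lichnerowicz formula, but only on finitely many boundary modes. Whyte used this to bound the dimension of the space of harmonic spinors by a count of boundary eigenvalues \cite[Theorem 3.6]{Whyte}. Related finiteness results on complete manifolds are due to Carron \cite{Carron}. Such bounds do not detect a torus summand. Its index is carried by bundles of large or infinite rank, and the number of bad modes grows with the rank.

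We use instead an invariant of the \emph{untwisted} operator. Let $A$ be the Dirac operator on the boundary, and let $\chi(\Sigma,H)$ be the spectral flow from $A-H/2$ to $A+H/2$. For a surface this is, up to rounding, $1/\pi$ times the total geodesic curvature. It has three properties.
\begin{enumerate}[$(1)$]
\item It is an integer, and it changes sign when a hypersurface is viewed from the other side. Hence it is additive under cutting.
\item It is at most $0$ on the boundary of any complete manifold of positive scalar curvature (Proposition \ref{prop:CV}). This is our version of the Cohn-Vossen inequality.
\item In even dimensions, it is at most $-4$ on the boundary of an essential region of positive scalar curvature (Proposition \ref{prop:drop}).
\end{enumerate}
The third property is the main point. If a suitable untwisted boundary problem on the region has index zero, then a trace argument shows that its twisted versions are all invertible. So each essential region uses up a definite amount of the finite quantity $-\chi(\Sigma,H)$, whatever the size and geometry of the region. The case $n\equiv 3\pmod 4$ is reduced to the even dimensional case by taking the product with a short circle.

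For constant positive $H$, property (2) amounts to the eigenvalue estimate of Hijazi, Montiel and Zhang \cite{HMZ}. Shifted Atiyah--Patodi--Singer conditions were applied to fill-ins by B\"ar \cite{Bar} and by Cecchini, Hirsch and Zeidler \cite{CHZ}. The use of a small potential at infinity follows Zhang \cite{Zhang}.

Theorem \ref{thm:finite-intro} can be read as a vanishing theorem for a $\varprojlim^1$ index. Let $M=Y_1\#Y_2\#\cdots$ be a connected sum of closed spin manifolds along a ray. Write $K_j=KO_n(C^\ast_r(\pi_1Y_j;\R))$, and let $\widetilde\alpha(Y_j)\in K_j$ be the Rosenberg index of $Y_j$ minus its untwisted index. These classes define an element
\begin{equation}\label{eq:lim1}
 \alpha_\infty(M)\in \prod_j K_j\Big/\bigoplus_j K_j\;\cong\; {\varprojlim_i}^1\, \bigoplus_{j>i}K_j .
\end{equation}

\begin{theorem}[cf. Theorem \ref{thm:class}]
Let $n\geq 8$ be divisible by $4$, and suppose each $\pi_1Y_j$ satisfies the Gromov--Lawson--Rosenberg conjecture. Then $M$ has a complete metric with nonnegative scalar curvature outside a compact set if and only if $\alpha_\infty(M)=0$.
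\end{theorem}

We do not answer Question \ref{q} in full. The method needs a spin structure. It also needs $n\not\equiv 1\pmod 4$, since in the remaining dimensions the conclusion of Theorem \ref{thm:finite-intro} is false for general regions (Remark \ref{rmk:necessary}). We do not know whether it holds there for connected summands. In those dimensions we prove instead that only finitely many ends have nonzero $\widehat A$-genus (Proposition \ref{prop:ends}).

Section \ref{sec:pre} defines essential regions and collects the facts we need on boundary value problems. Section \ref{sec:GB} proves the Cohn-Vossen and Gauss--Bonnet inequalities. Section \ref{sec:finite} contains the finiteness theorem and its applications.

\section{Preliminaries}\label{sec:pre}

Throughout the paper $n\geq 2$. A manifold with boundary is called complete if it is complete as a metric space.

\subsection{Essential regions}

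Let $V$ be a spin region of dimension $n$, let $\Gamma$ be a discrete group, and let $\varphi\colon V/\partial V\to B\Gamma$ be a continuous map. The fundamental class $[V,\partial V]$ lies in $\widetilde{KO}_n(V/\partial V)$. We denote by
\[ \alpha(V,\varphi)\in KO_n(C^\ast_r(\Gamma;\R)) \]
the image of $\varphi_\ast[V,\partial V]$ under the assembly map.

This class is an index on the double $Z$ of $V$. Map $Z$ to $V/\partial V$ by collapsing the second copy of $V$ together with a collar of $\partial V$ in the first. Let $L$ be the pullback to $Z$ of the Mishchenko bundle over $B\Gamma$. It is flat, and it is trivialized as a flat bundle over the collapsed set. The untwisted index of $Z$ vanishes because $Z$ is a spin boundary. Hence $\alpha(V,\varphi)$ is the index of the Dirac operator of $Z$ twisted by $L$.

Let $\eta$ be the generator of $KO_1(\R)=\Z/2$, and let $c$ denote complexification.

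\begin{definition}\label{def:ess}
Suppose $n\not\equiv 1\pmod 4$. The region $V$ is \emph{essential} if for some $\Gamma$ and $\varphi$ we have
\[
\begin{cases}
\alpha(V,\varphi)\neq 0 & \text{if } n\equiv 0 \pmod 4,\\
c\,\alpha(V,\varphi)\neq 0 & \text{if } n\equiv 2 \pmod 4,\\
\eta\,\alpha(V,\varphi)\neq 0 & \text{if } n\equiv 3 \pmod 4.
\end{cases}
\]
For even $n$, we say that $V$ has \emph{infinite $K$-area} if it carries Hermitian bundles $E$ with unitary connections of arbitrarily small curvature, which are trivial as flat bundles near $\partial V$ and satisfy
\[ \int_V\widehat A(V)\wedge(\mathrm{ch}\,E-\rk\, E)\neq 0 .\]
\end{definition}

Suppose $V$ is the complement of an open ball in a closed connected spin manifold $Y$. Then $V/\partial V\cong Y$. If $\varphi$ classifies the universal cover, $\alpha(V,\varphi)$ is the class $\widetilde\alpha(Y)$ of the introduction.

\begin{lemma}\label{lm:aspherical}
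Let $Y$ be a closed aspherical spin manifold of dimension $n\not\equiv 1\pmod 4$. If the assembly map $KO_\ast(Y)\to KO_\ast(C^\ast_r(\pi_1Y;\R))$ is injective, then the complement of an open ball in $Y$ is essential.
\end{lemma}
\begin{proof}
A degree one map $Y\to S^n$ sends $x=[V,\partial V]$ to a generator of the free $KO_\ast(\R)$-module $\widetilde{KO}_\ast(S^n)$. So $x$ has infinite order and $\eta x\neq 0$. The assembly map is $KO_\ast(\R)$-linear and injective, so the same holds for $\widetilde\alpha(Y)$. Finally, the kernel of $c$ is annihilated by $2$.
\end{proof}

The hypothesis holds if $\pi_1Y$ satisfies the Baum--Connes conjecture \cite{BK}, for example if it is amenable \cite{HK} or hyperbolic \cite{MY}.

\subsection{Boundary value problems}

Let $U$ be a complete spin manifold with finitely many components and compact boundary $\Sigma$. Let $S$ be its complex spinor bundle, $D$ its Dirac operator and $\nu$ the outer unit normal. On $S|_\Sigma$ put
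\[ A=-\nu\cdot D-\nabla_\nu-\frac H2 .\]
This is a self-adjoint elliptic operator on $\Sigma$ which anticommutes with Clifford multiplication by $\nu$. For odd $n$ it is the Dirac operator $D_\Sigma$ of $\Sigma$. For even $n$ it preserves the splitting $S=S^+\oplus S^-$ and is equivalent to $D_\Sigma\oplus(-D_\Sigma)$.

It is convenient to allow a weight. For a smooth vector field $X$ on $U$, set
\[ \Sc_X=\Sc-2\,\dv X-|X|^2,\qquad H_X=H+\langle X,\nu\rangle .\]
If $X=2\nabla\log u$, then $\Sc_X=u^{-1}(-4\Delta+\Sc)u$. For a compactly supported spinor $\psi$ we have
\begin{equation}\label{eq:lich}
\|D\psi\|^2=\big\|\nabla\psi-\tfrac12X^\flat\otimes\psi\big\|^2+\frac14\int_U\Sc_X|\psi|^2+\int_\Sigma\Big\langle\Big(A+\frac{H_X}2\Big)\psi,\psi\Big\rangle .
\end{equation}
For $X=0$ this is the integrated Lichnerowicz formula. The general case follows by expanding the square and integrating $X(|\psi|^2)$ by parts. The formula extends to compactly supported $H^1$ spinors, with the last term read as the pairing of $H^{-1/2}$ with $H^{1/2}$.

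\begin{definition}
For a smooth real function $h$ on $\Sigma$, let
\[ \chi(\Sigma,h)=\spf\Big\{A+\frac{sh}{2}\Big\}_{-1\leq s\leq 1}\in\Z .\]
Here the spectral flow is the net number of eigenvalues that pass from $(-\infty,0)$ to $[0,\infty)$.
\end{definition}

The integer $\chi$ is additive over the components of $\Sigma$. Reversing the normal replaces $A$ by $-A$. This does not affect $\chi(\Sigma,h)$, since Clifford multiplication by $\nu$ conjugates $A+sh/2$ to $-A+sh/2$. Reversing the path gives
\begin{equation}\label{eq:odd}
\chi(\Sigma,-h)=-\chi(\Sigma,h).
\end{equation}
For a constant $h_0\geq 0$, the number $-\chi(\Sigma,-h_0)$ counts the eigenvalues of $A$ in $[-h_0/2,h_0/2)$. Hence
\begin{equation}\label{eq:count}
-\chi(\Sigma,-h_0)\leq
\begin{cases}
2\N(\Sigma,h_0)& \text{if $n$ is even},\\
\N(\Sigma,h_0)& \text{if $n$ is odd}.
\end{cases}
\end{equation}

Let $B(h)$ be the boundary condition that $\psi|_\Sigma$ lie in the nonnegative spectral subspace of $A+h/2$. By a \emph{potential} we mean a smooth real function $f$ on $U$ which vanishes near $\Sigma$ and whose absolute value is a positive constant outside a compact set. If $U$ is compact, then $f=0$ is a potential.

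We use the following facts from the theory of B\"ar and Ballmann \cite[Sections 7 and 8]{BB}. The condition $B(h)$ is a generalized Atiyah--Patodi--Singer condition, and so it is elliptic. The operators $D\pm if$ are coercive at infinity. Therefore $D+if$ with boundary condition $B(h)$ is Fredholm, and the compactly supported $H^1$ spinors satisfying $B(h)$ form a core for it. Denote its index by $I(f,h)$. The index is constant along continuous families of elliptic boundary conditions, and it increases by $d$ when a $d$-dimensional space is added to the boundary condition.

\begin{lemma}\label{lm:sum}
We have $I(f,h)+I(-f,h)=\chi(\Sigma,h)+\dim\ker(A-h/2)$.
\end{lemma}
\begin{proof}
By Green's formula, the boundary condition adjoint to $B(h)$ is the image of $B(h)^\perp$ under Clifford multiplication by $\nu$. This is the positive spectral subspace of $A-h/2$. Adding $\ker(A-h/2)$ to it gives $B(-h)$. Hence
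\[ I(-f,-h)=-I(f,h)+\dim\ker(A-h/2). \]
Next, the spectral projection of $A+sh/2$ onto $(a,\infty)$ depends continuously on $s$ as long as $a$ is not an eigenvalue. Subdivide $[-1,1]$ into intervals on each of which some fixed $a$ has this property. On each interval the index with spectral cut $a$ is constant, and moving the cut to $0$ changes it by the number of eigenvalues passed. It follows that $I(-f,h)-I(-f,-h)=\chi(\Sigma,h)$.
\end{proof}

The following standard lemma lets us pass from nonnegative to positive scalar curvature.

\begin{lemma}\label{lm:weight}
Suppose each component of $U$ meets $\Sigma$, and $v$ is a smooth positive function on $U$ with $(-4\Delta+\Sc)v\geq 0$. For each $\delta>0$ there is a vector field $X$ with $\Sc_X>0$ on $U$ and $H_X\geq H+2\partial_\nu\log v-\delta$ on $\Sigma$.
\end{lemma}
\begin{proof}
Put $\Delta_vw=v^{-2}\dv(v^2\nabla w)$. Since each component has nonempty boundary, $-\Delta_v$ has a positive Dirichlet Green function. Choose smooth compactly supported functions $\phi_i\geq0$ on $U$ such that at every point some $\phi_i$ is positive. Let $w_i\geq 0$ be their Green potentials. If the numbers $a_i>0$ decrease fast enough, then $w=\sum a_iw_i$ converges smoothly on compact sets, and $-\Delta_vw>0$. The function $u=v(1+\varepsilon w)$ satisfies
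\[ (-4\Delta+\Sc)u=(1+\varepsilon w)(-4\Delta+\Sc)v-4\varepsilon v\Delta_vw>0 .\]
Take $X=2\nabla\log u$ with $\varepsilon>0$ small.
\end{proof}

\section{The Cohn-Vossen and Gauss--Bonnet inequalities}\label{sec:GB}

We begin with the sign of $\chi$ on a boundary. This step works in every dimension.

\begin{proposition}[Cohn-Vossen inequality]\label{prop:CV}
Let $U$ be a complete spin manifold with finitely many components and compact boundary $\Sigma$. Suppose $\Sc_X>0$ on $U$ and $h\leq H_X$ on $\Sigma$. Then for every potential $f$ and all sufficiently small $\varepsilon>0$,
\[ \chi(\Sigma,h)\leq I(\varepsilon f,h)\leq 0 .\]
In particular, $\chi(\Sigma,h)\leq 0$.
\end{proposition}
\begin{proof}
Let $\psi$ have compact support and satisfy $B(h)$. The boundary term in \eqref{eq:lich} is nonnegative, because $H_X\geq h$. Since $f$ vanishes near $\Sigma$, we obtain
\begin{align*}
\|(D\pm i\varepsilon f)\psi\|^2&\geq \|D\psi\|^2+\int_U\big(\varepsilon^2f^2-\varepsilon|\nabla f|\big)|\psi|^2\\
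&\geq\int_U\Big(\frac{\Sc_X}{4}+\varepsilon^2f^2-\varepsilon|\nabla f|\Big)|\psi|^2 .
\end{align*}
Outside a compact set $|f|$ is a positive constant, and on that compact set $\Sc_X$ has a positive minimum. So for small $\varepsilon$ the function in parentheses has a positive lower bound on $U$. Both operators are then injective, and $I(\pm\varepsilon f,h)\leq 0$. By Lemma \ref{lm:sum},
\[ \chi(\Sigma,h)\leq I(\varepsilon f,h)+I(-\varepsilon f,h)\leq I(\varepsilon f,h). \qedhere\]
\end{proof}

Now let $V$ be a region of even dimension and let $h$ be a smooth function on $\partial V$. The condition $B(h)$ respects the grading. So it defines Fredholm operators
\[ P^\pm\colon H^1(V,S^\pm;B(h))\to L^2(V,S^\mp), \]
the two halves of $D$. Let $i^\pm$ be their indices. Lemma \ref{lm:sum} with $f=0$ gives
\begin{equation}\label{eq:chiral}
\chi(\partial V,h)\leq 2(i^++i^-).
\end{equation}

Given $\varphi\colon V/\partial V\to B\Gamma$, let $\B$ be the complex reduced $C^\ast$-algebra of $\Gamma$. We regard $L$ as a flat bundle of Hilbert $\B$-modules. As $L$ is trivialized near $\partial V$, the condition $B(h)$ also makes sense for sections of $S\otimes L$. To be precise, write $L$ as the image of a smooth projection $p\colon V\to M_k(\B)$ which is constant near $\partial V$, compatibly with the trivialization there. The twisted Sobolev module is the image of $p$ on $H^1(V,S^\pm;B(h))\otimes\B^k$. Let $P^\pm_L$ be the twisted Dirac operator, viewed as a bounded adjointable operator from this module to $L^2(V,S^\mp\otimes L)$, as in \cite{MF}.

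The next lemma is a relative index theorem. Its proof is the usual rotation argument (cf. \cite{GL83, Bunke}).

\begin{lemma}\label{lm:excision}
The operators $P_L^\pm$ are Fredholm over $\B$, and
\begin{equation}\label{eq:excision}
\ind(P^\pm_L)=\ind(P^\pm\otimes 1_\B)\pm c\,\alpha(V,\varphi)\quad\text{in } K_0(\B).
\end{equation}
If $n\equiv 0\pmod 4$, the indices of these operators are defined in $KO_n(C_r^\ast(\Gamma;\R))$, and the same formula holds there with $\alpha(V,\varphi)$ in place of $c\,\alpha(V,\varphi)$.
\end{lemma}
\begin{proof}
Let $Z$ be the double of $V$. Choose smooth real functions $a,b$ on $Z$ with $a^2+b^2=1$, such that $a$ is supported in the interior of $V$ and $b$ is supported where $L$ is trivialized. Given a section $\psi$ of $S\otimes L$ over $V$ and a section $\phi$ of $S\otimes\B$ over $Z$, put
\[ R(\psi,\phi)=(b\psi+a\phi,\ -a\psi+b\phi). \]
The first entry is read as a section of $S\otimes \B$ over $V$, and the second as a section of $S\otimes L$ over $Z$. Since $a=0$ near $\partial V$, the map $R$ preserves the boundary condition. It is an isomorphism of both the $H^1$ and the $L^2$ modules, with inverse given by the transposed matrix.

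The difference
\[ R\,\big(P_L^\pm\oplus (D_Z^\pm\otimes 1_\B)\big)-\big((P^\pm\otimes 1_\B)\oplus D^\pm_{Z,L}\big)\,R \]
has order zero, so it is compact as an operator from $H^1$ to $L^2$. The three operators other than $P_L^\pm$ are Fredholm, and therefore so is $P^\pm_L$. Formula \eqref{eq:excision} follows, because $D_Z^\pm$ has index zero and $D^\pm_{Z,L}$ has index $\pm c\,\alpha(V,\varphi)$.

If $n\equiv0\pmod 4$, there is a parallel antilinear isometry $J$ of $S$ which preserves $S^\pm$ and commutes with Clifford multiplication. It satisfies $J^2=1$ for $n\equiv 0$ and $J^2=-1$ for $n\equiv 4\pmod 8$. As $h$ is real, $J$ commutes with $A+h/2$ and preserves $B(h)$. The tensor product of $J$ with the conjugation of $\B$ commutes with all the operators above. So the argument takes place in Hilbert modules over $C_r^\ast(\Gamma;\R)$ in the first case, and over $C_r^\ast(\Gamma;\R)\otimes\mathbb H$ in the second. In each case the $K_0$-group of the algebra is $KO_n(C_r^\ast(\Gamma;\R))$.
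\end{proof}

\begin{proposition}\label{prop:drop}
Let $V$ be a spin region of even dimension with $\Sc_X>0$ on $V$.
\begin{enumerate}[$(1)$]
\item If $V$ is essential, then $\chi(\partial V,H_X)\leq -4$.
\item If $V$ has infinite $K$-area, then $\chi(\partial V,H_X)\leq -2$.
\end{enumerate}
\end{proposition}
\begin{proof}
Take $h=H_X$. By \eqref{eq:lich} the operators $P^\pm$ are injective, so $i^\pm\leq 0$.

For (1), choose $\varphi$ as in Definition \ref{def:ess}. Since $L$ is flat, \eqref{eq:lich} holds for sections of $S\otimes L$ as an identity in $\B$. Its boundary term is positive in $\B$ on the domain of $P^\pm_L$. Indeed, by density it suffices to consider a section whose boundary value is a finite sum $\sum\psi_k\otimes b_k$ with $\psi_k$ satisfying $B(h)$. The boundary term is then $\sum b_k^\ast\, t_{kl}\, b_l$, where $(t_{kl})$ is the Gram matrix of the $\psi_k$ for the nonnegative form defined by $A+h/2$. As $V$ is compact, it follows that
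\[ \langle P_L^\pm\psi,P_L^\pm\psi\rangle_{L^2}\geq \delta\,\langle\psi,\psi\rangle_{H^1} \]
for some $\delta>0$. Thus the Fredholm operator $P_L^\pm$ is injective with closed range. Its cokernel $Q^\pm$ is a finitely generated projective $\B$-module, and $\ind(P^\pm_L)=-[Q^\pm]$.

Let $\tau$ be the canonical trace on $\B$. By Atiyah's $L^2$-index theorem \cite{Atiyah, Schick}, the trace of $c\,\alpha(V,\varphi)$ equals the untwisted index of $Z$, which is zero. So \eqref{eq:excision} gives
\[ \tau[Q^\pm]=-i^\pm .\]
Suppose $i^+=0$. Then $P^+$ is invertible. Since $\tau$ is faithful, $Q^+=0$, and $P_L^+$ is invertible too. Lemma \ref{lm:excision} now shows that $c\,\alpha(V,\varphi)=0$, and that $\alpha(V,\varphi)=0$ if $n\equiv0\pmod 4$. This contradicts the choice of $\varphi$. Hence $i^+\leq -1$, and in the same way $i^-\leq-1$. Statement (1) follows from \eqref{eq:chiral}.

For (2), choose $E$ as in Definition \ref{def:ess}, so flat that its curvature term in the Lichnerowicz formula has norm less than $\frac14\min_V\Sc_X$. Then the operators $P_E^\pm$ are injective. Extend $E$ trivially to $Z$. The proof of Lemma \ref{lm:excision} and the Atiyah--Singer theorem give
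\[ 0\geq\ind(P_E^\pm)=\rk(E)\, i^\pm\pm\int_V\widehat A(V)\wedge(\mathrm{ch}\,E-\rk\,E). \]
The integral is nonzero, so at least one of the integers $i^\pm$ is negative. Now apply \eqref{eq:chiral}.
\end{proof}

We can now prove the Gauss--Bonnet inequality in its weighted form.

\begin{theorem}\label{thm:GBX}
Let $U$ be a complete spin manifold of dimension $n\not\equiv 1\pmod 4$ with finitely many components and compact boundary $\Sigma$. Suppose $\Sc_X>0$ on $U$ and $H_X\geq-h_0$ on $\Sigma$. If $U$ contains $N$ disjoint essential regions, then $2N\leq\N(\Sigma,h_0)$. If $n$ is even and $U$ contains $N$ disjoint regions of infinite $K$-area, then $N\leq \N(\Sigma,h_0)$.
\end{theorem}
\begin{proof}
Let $V_1,\dots,V_N$ be the regions, and let $h_j$ be the function $H_X$ on $\partial V_j$, computed with the outer normal of $V_j$. Removing the interiors of the $V_j$ from $U$ leaves a complete manifold with boundary $\Sigma\sqcup\bigsqcup_j\partial V_j$. Its weighted mean curvature along $\partial V_j$ is $-h_j$. Proposition \ref{prop:CV} and \eqref{eq:odd} give
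\begin{equation}\label{eq:add}
-\sum_{j=1}^N\chi(\partial V_j,h_j)\leq-\chi(\Sigma,-h_0).
\end{equation}
If $n$ is even, the right-hand side is at most $2\N(\Sigma,h_0)$ by \eqref{eq:count}. By Proposition \ref{prop:drop}, the left-hand side is at least $4N$ for essential regions, and at least $2N$ for regions of infinite $K$-area. This proves the even dimensional case.

Suppose $n\equiv 3\pmod 4$. Let $C$ be a circle of length $\ell$ with the nonbounding spin structure. Its index is $\eta$. Let $\varphi'$ be the composition of a map $\varphi\colon V_j/\partial V_j\to B\Gamma$ with the projection from $(V_j\times C)/\partial(V_j\times C)$. Then
\[ \alpha(V_j\times C,\varphi')=\eta\,\alpha(V_j,\varphi). \]
So the $V_j\times C$ are disjoint essential regions in $U\times C$, whose dimension is divisible by $4$. The product metric and the pullback of $X$ satisfy the same curvature bounds as before. The even dimensional case gives $2N\leq\N(\Sigma\times C,h_0)$.

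The spinor bundles of $\Sigma$ and $\Sigma\times C$ have the same rank. The square of the Dirac operator of $\Sigma\times C$ has eigenvalues $\lambda^2+(2\pi k/\ell)^2$, where $k\in\Z$ and $\lambda$ runs over the spectrum of $D_\Sigma$. For small $\ell$ only $k=0$ contributes to the count, and $\N(\Sigma\times C,h_0)=\N(\Sigma,h_0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:GB}]
Choose $\delta>0$ so small that $\N(\Sigma,h_0+\delta)=\N(\Sigma,h_0)$. Apply Lemma \ref{lm:weight} with $v=1$, and then Theorem \ref{thm:GBX}.
\end{proof}

\begin{remark}\label{rmk:sharp}
Take a closed flat surface of genus $g\geq1$ with a single cone point of angle $2\pi(2g-1)$. After rescaling, remove the disc of radius $1$ about that point. The resulting surface contains $g$ disjoint essential regions. Its boundary has $H=-1$ and carries the bounding spin structure. The Dirac eigenvalues of the boundary are $(k+\frac12)/(2g-1)$ with $k\in\Z$, and exactly $2g$ of them lie in $[-\frac12,\frac12]$. So equality holds in Theorem \ref{thm:GB}.

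In every dimension covered by the theorem, the interval $[-h_0/2,h_0/2]$ cannot be replaced by a shorter symmetric one. Indeed, a large flat torus with a unit ball removed has $h_0=n-1$, while the Dirac eigenvalues of the unit sphere closest to zero are $\pm(n-1)/2$.
\end{remark}

\section{Finiteness at infinity}\label{sec:finite}

We say that $-4\Delta+\Sc$ is nonnegative outside a compact set $K\subset M$ if
\[ \int_M4|\nabla u|^2+\Sc\, u^2\geq0\quad\text{for all } u\in C_c^\infty(M- K). \]
This holds in particular if $\Sc\geq 0$ on $M-K$.

\begin{theorem}\label{thm:finite}
Let $M$ be a connected complete spin manifold of dimension $n\not\equiv1\pmod 4$. Suppose $-4\Delta+\Sc$ is nonnegative outside a compact set. Then the complement of some compact subset of $M$ contains no essential region and, if $n$ is even, no region of infinite $K$-area.
\end{theorem}
\begin{proof}
We may assume that $M$ is noncompact and that the operator is nonnegative outside a nonempty smooth compact domain $K$. By the theorem of Fischer-Colbrie and Schoen \cite{FCS}, there is a positive function $v$ on $M-K$ with $(-4\Delta+\Sc)v=0$. Choose a smooth compact domain containing $K$ in its interior, and let $U$ be the closure of its complement. Every component of $U$ meets the compact hypersurface $\Sigma=\partial U$.

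Lemma \ref{lm:weight} provides a vector field $X$ on $U$ with $\Sc_X>0$. Since $\Sigma$ is compact, $H_X\geq -h_0$ for some $h_0\geq 0$. If the theorem were false, we could choose inductively infinitely many disjoint regions in $U$, all essential or all of infinite $K$-area. This contradicts Theorem \ref{thm:GBX}.
\end{proof}

\begin{corollary}\label{cor:minimal}
The conclusion of Theorem \ref{thm:finite} holds for a connected complete manifold $M$ of dimension $n\not\equiv 1\pmod 4$ in each of the following cases.
\begin{enumerate}[$(1)$]
\item $M$ is a two-sided minimal hypersurface of finite Morse index in a spin manifold of nonnegative scalar curvature.
\item $M$ is spin, $n\geq3$, a Sobolev inequality $\|u\|_{2n/(n-2)}\leq C\|\nabla u\|_2$ holds for $u\in C_c^\infty(M)$, and the negative part of $\Sc$ lies in $L^{n/2}$.
\end{enumerate}
\end{corollary}
\begin{proof}
In case (1), $M$ inherits a spin structure, and it is stable outside a compact set \cite{FC}. By the Gauss equation, stability implies that $-2\Delta+\Sc$ is nonnegative there. In case (2), the $L^{n/2}$ norm of the negative part of $\Sc$ is at most $4/C^2$ outside a large compact set, and H\"older's inequality applies. In both cases $-4\Delta+\Sc$ is nonnegative outside a compact set.
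\end{proof}

\begin{remark}\label{rmk:necessary}
The restriction on the dimension is necessary. Let $F$ be a product of $k\geq 1$ Ricci-flat K3 surfaces, and let $M=F\times\R$, so that $n=4k+1$. Each region $V=F\times[j,j+1]$ has an evident map $\varphi\colon V/\partial V\to S^1=B\Z$. The class $\alpha(V,\varphi)$ has infinite order, since $\widehat A(F)\neq0$.

The maps $c$ and $\eta$ in Definition \ref{def:ess} cannot be dropped either. With $F=S^1$ or $F=T^2$, given the nonbounding spin structure, the same construction yields flat manifolds containing infinitely many disjoint regions with $\alpha(V,\varphi)\neq0$.
\end{remark}

The next proposition shows that ends like those in the first example are finite in number.

\begin{proposition}\label{prop:ends}
Let $U$ be a connected complete spin manifold of dimension $n\equiv 1\pmod 4$ with nonempty compact boundary $\Sigma$. Suppose $\Sc\geq0$ and $H\geq -h_0$. Let $E_1,\dots,E_p$ be disjoint, closed, noncompact codimension zero submanifolds of $U$ with compact boundaries, none of which meets $\Sigma$. Then
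\[ \sum_{j=1}^p|\widehat A(\partial E_j)|\leq\N(\Sigma,h_0). \]
\end{proposition}
\begin{proof}
By Lemma \ref{lm:weight}, after increasing $h_0$ slightly without changing $\N(\Sigma,h_0)$, we have a vector field with $\Sc_X>0$ and $H_X\geq-h_0$. For each $\sigma\in\{\pm1\}^p$, choose a potential $f_\sigma$ which outside a compact set equals $\sigma_j$ on $E_j$ and $1$ elsewhere. By Proposition \ref{prop:CV} and \eqref{eq:count}, for small $\varepsilon$ all the integers $I(\varepsilon f_\sigma,-h_0)$ lie in $[-\N(\Sigma,h_0),0]$.

Extend the metric to a complete metric on the double of $U$. Extend the $f_\sigma$ by one fixed potential on the second copy. The rotation argument of Lemma \ref{lm:excision} shows that the differences between the indices for different $\sigma$ are the same on $U$ as on its double. On the double, the Callias index theorem \cite{Anghel} identifies the index, up to a universal sign, with the $\widehat A$-genus of a hypersurface separating the ends where the potential is positive from those where it is negative. So changing $\sigma_j$ from $-1$ to $1$ changes the index by $\pm\widehat A(\partial E_j)$, with a sign independent of $\sigma$. The largest and smallest indices therefore differ by $\sum_j|\widehat A(\partial E_j)|$.
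\end{proof}

We end with the application to infinite connected sums. We say that a group $\Gamma$ satisfies the Gromov--Lawson--Rosenberg conjecture in dimension $n$ if every closed connected spin $n$-manifold with fundamental group $\Gamma$ and vanishing index in $KO_n(C^\ast_r(\Gamma;\R))$ has a metric of positive scalar curvature. Free abelian groups and free groups have this property for $n\geq5$ \cite{RS}.

\begin{theorem}\label{thm:class}
Let $n\geq 8$ be divisible by $4$. Let $M=Y_1\#Y_2\#\cdots$ be a connected sum, along a ray, of closed connected spin $n$-manifolds whose fundamental groups satisfy the Gromov--Lawson--Rosenberg conjecture in dimension $n$. The following are equivalent.
\begin{enumerate}[$(1)$]
\item $M$ has a complete metric with $\Sc\geq 0$ outside a compact set.
\item $M$ has a complete metric with $\Sc\geq 1$ outside a compact set.
\item The class $\alpha_\infty(M)$ of \eqref{eq:lim1} vanishes, that is, $\widetilde\alpha(Y_j)=0$ for all but finitely many $j$.
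\end{enumerate}
\end{theorem}
\begin{proof}
Clearly (2) implies (1). Let $W_j$ be the complement of an open ball in $Y_j$. The manifold $M$ contains disjoint copies of the $W_j$ which leave every compact set, and $W_j$ is essential if $\widetilde\alpha(Y_j)\neq0$. So (1) implies (3) by Theorem \ref{thm:finite}.

Assume (3). We first show that if $\widetilde\alpha(Y_j)=0$, then $W_j$ has a metric of positive scalar curvature which is a product near the boundary. By surgery, $Y_j$ is spin bordant to a $2$-connected manifold $F_j$. The Rosenberg index of $Y_j\#(-F_j)$ is $\widetilde\alpha(Y_j)=0$, so this manifold has a metric of positive scalar curvature.

The complement of a ball in $F_j$ is built from a disc by attaching handles of index at most $n-3$. By \cite{Gajer} it has a metric of positive scalar curvature with product collar. Taking the interior connected sum, we get such a metric on the complement of a ball in $Y_j\#(-F_j)\#F_j$. Since $(-F_j)\#F_j$ is a spin boundary, the sphere is obtained from it by surgeries of codimension at least $3$. These surgeries can be performed away from a ball. The surgery theorem \cite{GL80, SY} now gives the required metric on $W_j$.

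Choose $j_0$ with $\widetilde\alpha(Y_j)=0$ for $j\geq j_0$, and let $g_{j_0}$ be the round metric on $S^{n-1}$. Suppose a metric $g_j$ of positive scalar curvature on $S^{n-1}$ has been defined. Join $W_j$ to the outgoing end of the cylinder $(S^{n-1}\times[0,1],g_j+dt^2)$ by a $1$-handle. The result $T_j$ is diffeomorphic to $Y_j$ with two open balls removed. By \cite{Gajer}, it has a metric of positive scalar curvature which is a product near the boundary and restricts to $g_j$ on the incoming sphere. Let $g_{j+1}$ be its restriction to the outgoing sphere.

Multiply the metric of $T_j$ by a constant $r_j^2$ so that its scalar curvature is at least $2$. Join $T_j$ to $T_{j+1}$ by a cylinder of length at least $1$ with metric $dt^2+r(t)^2g_{j+1}$. Here $r(t)$ passes monotonically from $r_j$ to $r_{j+1}$ and is constant near both ends. Each slice has scalar curvature at least $2$, so the cylinder has $\Sc\geq1$ if $r$ varies slowly enough. This defines a complete metric with $\Sc\geq1$ on a neighborhood of infinity in $M$. Any extension over the remaining compact part proves (2).
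\end{proof}

\end{document}
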